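\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The polynomial method in arbitrary complexity]{The polynomial method for binary linear configurations of arbitrary complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ and $\Psi$ be systems of linear forms over $\F_2$. We prove that the density of $\Psi$-configurations in subsets of $\F_2^n$ is bounded below by a fixed power of the density of $\Phi$-configurations if and only if some linear map carries $\Psi$ into $\Phi$. The systems may have any complexity and need not be translation-invariant. We deduce that dense families of configurations contain blow-ups of the optimal logarithmic order, that the geometric Erd\H os--Stone theorem over $\F_2$ has a power-saving error term, and that systems of bounded critical number are Ramsey in dimension singly exponential in their number of variables. We also obtain polynomial removal lemmas for systems of unbounded complexity.

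The proof applies the Croot--Lev--Pach polynomial method one variable at a time, passing a low-degree polynomial from each stage to the next. It gives an exponential bound for skew corners in every dimension and every characteristic. In odd characteristic we obtain only a special case of the main inequality, which includes Brauer quadruples in $\F_3^n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The polynomial method of Croot, Lev and Pach \cite{CLP} and Ellenberg and Gijswijt \cite{EG} gives power savings in $\F_p^n$ that Fourier analysis has not matched. Its scope has seemed narrow, since the underlying degree count needs a system with more than twice as many unknowns as equations \cite{Gijswijt,Sauermann}. Prendiville \cite{Prendiville} combined the method with quadratic regularity to treat certain configurations of complexity two, and pointed out that it does not yet cover all systems of complexity one. For Brauer quadruples, which are not translation-invariant, he turned instead to a density increment on quadratic level sets. We show here that in characteristic two the polynomial method proves a counting inequality which requires neither low complexity nor translation invariance.

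\begin{definition}[Systems, densities and homomorphisms]
A \emph{system} in $d$ variables over $\F_p$ is a set $\Phi\subset\F_p^d\setminus\{0\}$, whose elements we regard as linear forms. For $A\subset\F_p^n$ put
$$
t_\Phi(A):=\E_{x_1,\dots,x_d\in\F_p^n}\prod_{\phi\in\Phi}1_A\bigl(\phi(x_1,\dots,x_d)\bigr).
$$
This is the probability that $L(\Phi)\subset A$ for a uniformly random linear map $L:\F_p^d\to\F_p^n$. If this inclusion holds for an injective $L$, then $A$ contains a \emph{copy} of $\Phi$. For a system $\Psi$ in $e$ variables, write $\Psi\to\Phi$ if some linear map $\F_p^e\to\F_p^d$ sends $\Psi$ into $\Phi$. The \emph{critical number} of $\Phi$ is the least codimension of a subspace of $\F_p^d$ disjoint from $\Phi$.
\end{definition}

Throughout we write $C_k:=20^{4^k}$. We have not tried to optimise this constant.

\begin{theorem}[Polynomial domination]\label{thm:main}
Let $\Phi$ and $\Psi$ be systems over $\F_2$, where $\Phi$ has critical number $k$ and $\Psi$ has $e$ variables. If $\Psi\to\Phi$, then for every $n$ and every $A\subset\F_2^n$ we have
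\begin{equation}\label{eq:main}
t_\Psi(A)\geq t_\Phi(A)^{C_k^e}.
\end{equation}
Otherwise there is a set $A$ with $t_\Phi(A)>0$ and $t_\Psi(A)=0$.
\end{theorem}

A system $\Psi$ is translation-invariant precisely when it maps to the system consisting of the single form $x$. With that choice of $\Phi$, the inequality \eqref{eq:main} is Szemer\'edi's theorem with polynomial supersaturation. Over $\F_2$ this case follows from the Cauchy--Schwarz inequality, and over $\F_3$ from the cap set theorem; see \cite{FoxPham,FY}. For general $\Phi$, the multidimensional Szemer\'edi theorem \cite{FK} shows that $t_\Psi(A)$ is bounded below by some function of $t_\Phi(A)$, and our point is that this function is a power. The analogous fact for graphs is a consequence of Cauchy--Schwarz (see \cite{KR} for a study of the exponents). For linear forms no argument insensitive to the characteristic can succeed, as we explain in Appendix \ref{sec:odd}.

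We give four applications. Define the \emph{blow-up} $\Phi[m]:=\Phi\times\{0,1\}^m$, the system with forms
$$
\phi(x_1,\dots,x_d)+\sum_{i\in I}h_i\qquad(\phi\in\Phi,\ I\subset\{1,\dots,m\}).
$$
Over $\F_2$ this replaces each point of a configuration by a coset of one common $m$-dimensional subspace. Our first application is an arithmetic counterpart of Nikiforov's theorem \cite{Nikiforov} on blow-ups in graphs.

\begin{corollary}[Blow-ups of logarithmic order]\label{cor:blowup}
Let $\Phi$ be a system over $\F_2$ in $d$ variables, of critical number $k$. If $A\subset\F_2^n$ satisfies $t_\Phi(A)\geq\delta>0$ and
$$n\geq C_k^m\log_2(1/\delta)+d+m,$$
then $A$ contains a copy of $\Phi[m]$.
\end{corollary}

Extending a theorem of Bose and Burton \cite{BB}, Geelen and Nelson \cite{GN} proved that the largest density of a set with no copy of a system of critical number $k$ is $1-2^{1-k}+o(1)$. We know of no earlier power saving in the error term for general systems with $k\geq2$.

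\begin{corollary}[Geometric Erd\H os--Stone with a power saving]\label{cor:es}
Let $\Psi$ be a system over $\F_2$ in $e$ variables, of critical number $k\geq1$. If $A\subset\F_2^n$ contains no copy of $\Psi$, then
$$
|A|/2^n\leq 1-2^{1-k}+8\cdot2^{-n/C_k^e}.
$$
\end{corollary}

Both corollaries have the correct shape. Write $\Pi_k:=\F_2^k\setminus\{0\}$. The system $\Pi_k[e-k]$ has $e$ variables and critical number $k$.

\begin{proposition}[Lower bound for the error term]\label{prop:lower}
Suppose that $k\geq1$, $2^{e-k}\geq2(e+1)$ and $n\geq2k+4$. Put $\theta:=2^{-(e+1)2^{k-e}n}$. Then some $A\subset\F_2^n$ of density at least $1-2^{1-k}+2^{-k}\theta$ contains no copy of $\Pi_k[e-k]$.
\end{proposition}

\begin{proof}
Take a subspace $H$ of codimension $k-1$. Form $R\subset H$ by keeping each element independently with probability $\theta$, and put $A:=(\F_2^n\setminus H)\cup R$. If $L:\F_2^e\to\F_2^n$ is injective, then $L^{-1}(H)$ has dimension at least $e-k+1$, so it contains at least $2^{e-k}$ elements of $\Pi_k[e-k]$. Hence $A$ contains a copy with probability at most $2^{en}\theta^{2^{e-k}}=2^{-n}\leq1/4$. Since $\theta|H|\geq8$, Chebyshev's inequality gives $|R|\geq\theta|H|/2$ with probability at least $1/2$.
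\end{proof}

Thus the exponent of the saving in Corollary \ref{cor:es} must decay exponentially in $e$. Taking $e$ minimal with $2^{e-k}\geq(e+1)n$, and using Lemma \ref{lem:greedy} below, we also obtain sets with $t_{\Pi_k}(A)\gg_k1$ and no blow-up of order $(1+o(1))\log_2n$. So for fixed $\Phi$ and $\delta$, the order $m\gg\log n$ in Corollary \ref{cor:blowup} cannot be improved in general.

\begin{corollary}[Singly exponential Ramsey bounds]\label{cor:ramsey}
The following hold.
\begin{enumerate}
\item[(i)] If $\Psi$ is a system over $\F_2$ in $e$ variables, of critical number $k\geq1$, then every $r$-colouring of $\F_2^n\setminus\{0\}$ has a monochromatic copy of $\Psi$ for some $n\ll_{k,r}C_k^e$.
\item[(ii)] If $s,t\geq1$ and $n\geq(3C_s^t)^s$, then every red-blue colouring of $\F_2^n\setminus\{0\}$ has a red copy of $\Pi_s$ or a blue copy of $\Pi_t$.
\end{enumerate}
\end{corollary}

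A random two-colouring has no monochromatic $\Pi_k[e-k]$ when $en<2^{e-1}-1$, so the exponential growth in (i) is necessary. In (ii), a bound exponential in $t$ was known for $s\leq3$ \cite{FY}, and a polynomial bound for $s=2$ \cite{HP}. The general bounds in the literature are of tower type; see \cite{BK,FY}.

Say that a system $\Phi$ over $\F_2$ has \emph{polynomial removal} if there is a constant $C$ with the following property: whenever $0<\eps\leq1/2$ and $A\subset\F_2^n$ satisfies $t_\Phi(A)\leq\eps^C$, deleting at most $\eps2^n$ elements of $A$ leaves a set $A'$ with $t_\Phi(A')=0$. Removal lemmas for general systems \cite{KSV,Shapira} have far weaker bounds.

\begin{corollary}[Polynomial removal]\label{cor:removal}
Let $\Phi$ and $\Psi$ be systems over $\F_2$ with $\Psi\to\Phi$ and $\Phi\to\Psi$. Then $\Psi$ has polynomial removal if and only if $\Phi$ does. In particular, every system of critical number two which contains three forms summing to zero has polynomial removal.
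\end{corollary}

This covers the systems $\Pi_2[m]$, whose complexity is unbounded. It also covers the system $\{x_u+x_v:uv\text{ an edge}\}$ of any four-colourable graph containing a triangle. Already for $K_4$ there are six unknowns and three equations, so the direct degree count fails.

Theorem \ref{thm:main} comes from an inequality valid in every characteristic. Call a system \emph{monic of depth $k$} if the first non-zero coefficient of each form equals $1$ and occurs among the first $k$ variables.

\begin{theorem}[Doubling a monic system]\label{thm:double}
Let $p$ be prime, let $\Phi$ be a monic system of depth $k\geq1$ in $d$ variables over $\F_p$, and let $A_\phi\subset\F_p^n$ for $\phi\in\Phi$. Then
$$
\E_{x,h}\prod_{\phi\in\Phi}1_{A_\phi}\bigl(\phi(x)\bigr)1_{A_\phi}\bigl(\phi(x)+h\bigr)\geq\Bigl(\E_x\prod_{\phi\in\Phi}1_{A_\phi}\bigl(\phi(x)\bigr)\Bigr)^{(10p)^{4^k}},
$$
where $x$ ranges over $(\F_p^n)^d$ and $h$ over $\F_p^n$.
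\end{theorem}

The Brauer system $\{x,x+y,x+2y,y\}$ is monic of depth two. In \S\ref{sec:apps} we use this to extend Prendiville's Ramsey bound in $\F_3^n$ to all blow-ups of the Brauer quadruple.

Behind Theorem \ref{thm:double} lies a multidimensional density theorem. For $S\subset(\F_p^n)^k$, let $S_j$ denote the projection of $S$ to the coordinates $j,\dots,k$. A \emph{skew corner} in $S$ is a pair $(x,h)\in S\times\F_p^n$ such that
$$
(x_j+h,\,x_{j+1},\dots,x_k)\in S_j\qquad(1\leq j\leq k).
$$

\begin{theorem}[Exponential bound for skew corners in every dimension]\label{thm:skew}
Let $p$ be prime, let $k,n\geq1$ and put $c:=(10p)^{-4^k/2}$. If $S\subset(\F_p^n)^k$ has density greater than $2k\exp(-cn)$, then $S$ contains a skew corner with $h\neq0$. One may also require $h$ to be a common zero of any given polynomials which vanish at the origin and whose degrees sum to less than $n/2$.
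\end{theorem}

Planar skew corners were studied by Pratt \cite{Pratt}, and an exponential bound for $k=2$ is due to Pohoata and Zakharov \cite{PZ}. Their theorem could replace ours in the results above that concern critical number two, although we have not seen these consequences drawn. The new difficulty begins at $k=3$, where a skew corner involves nine coordinates but only four free variables. We overcome it by eliminating the variables in turn. At each stage we record not merely that admissible differences $h$ exist, but that they contain the support of a low-degree polynomial which is non-zero at the origin. For a single set this is a dual form of the Croot--Lev--Pach lemma, in the spirit of Green \cite{Green} and Petrov \cite{Petrov}. Our contribution is to show that the property is reproduced at the next stage, even though the polynomial depends arbitrarily on the remaining variables.

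We have not proved Theorem \ref{thm:main} in odd characteristic. For $p\geq5$ it would imply an exponential bound for four-term progressions, which remains open, and we make no progress on the translation-invariant systems of complexity one mentioned in \cite{Prendiville}. The following case may be more accessible.

\begin{conjecture}[Ternary domination]\label{conj}
If $\Psi\to\Phi$ are systems over $\F_3$, then there exists $C$ such that $t_\Psi(A)\geq t_\Phi(A)^C$ for every $n$ and every $A\subset\F_3^n$.
\end{conjecture}

\subsection{Paper organisation}
The inductive step is established in \S\ref{sec:cert} and iterated in \S\ref{sec:skew} to give Theorem \ref{thm:skew}. In \S\ref{sec:count} we count skew corners and deduce Theorems \ref{thm:double} and \ref{thm:main}. The corollaries are derived in \S\ref{sec:apps}. Appendix \ref{sec:odd} concerns the obstacles in odd characteristic.

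\subsection{Notation}
We write $G:=\F_p^n$ and $\Delta:=(p-1)n$. Each function $G\to\F_p$ is a unique linear combination of the \emph{reduced} monomials $x^\alpha$, those with $\alpha\in\{0,\dots,p-1\}^n$. Its degree is the largest $|\alpha|=\sum_i\alpha_i$ that occurs. Reducing a polynomial does not increase its degree, and
\begin{equation}\label{eq:sum}
\sum_{x\in G}f(x)=0\qquad\text{whenever }\deg f<\Delta.
\end{equation}
The symbol $\E$ denotes a uniform average. We write $X\ll Y$ for $X\leq CY$, with subscripts indicating what the constant $C$ may depend on. We often use that a uniformly random linear map $\F_p^d\to\F_p^n$ fails to be injective with probability less than $p^{d-n}$.

\section{Low-degree polynomials supported on difference sets}\label{sec:cert}

This section contains the step that we shall iterate. We need two standard estimates.

\begin{lemma}[Counting monomials]\label{lem:count}
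Let $\lambda>0$ and $0<\rho\leq1$.
\begin{enumerate}
\item[(i)] At most $p^n\exp(-2\lambda^2n)$ reduced monomials have degree at most $(\frac12-\lambda)\Delta$. The same bound holds for those of degree at least $(\frac12+\lambda)\Delta$.
\item[(ii)] At most $\exp(p\rho^{1/2}n)$ reduced monomials have degree at most $\rho\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Hoeffding's inequality for a sum of $n$ independent uniform elements of $\{0,\dots,p-1\}$. For (ii), the number in question is at most $z^{-\rho\Delta}(1-z)^{-n}$ for any $0<z<1$. Take $z:=\rho^{1/2}/2$. Then $\rho\log(1/z)\leq\rho^{1/2}$ and $-\log(1-z)\leq2z=\rho^{1/2}$, which gives the bound.
\end{proof}

\begin{definition}[Certificate]
A \emph{certificate} for $W\subset G$ is a function $P:G\to\F_p$ with $P(0)\neq0$ which vanishes outside $W$.
\end{definition}

\begin{lemma}[Propagation of certificates]\label{lem:step}
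Let $0<\rho\leq1$ and let $B\subset G$ satisfy $|B|>2p^n\exp(-\rho^{1/2}n)$. Suppose that for each $y\in B$ we are given a set $W_y\subset G$ with a certificate of degree at most $\rho\Delta$. Then
$$
W:=\{h\in G:\text{there exists $y\in B$ with $y+h\in B$ and $h\in W_y$}\}
$$
has a certificate of degree at most $3p^{1/2}\rho^{1/4}\Delta$.
\end{lemma}

\begin{proof}
Write the certificate for $W_y$ as
$$
P_y(h)=\sum_{|\alpha|\leq\rho\Delta}c_\alpha(y)h^\alpha.
$$
We know nothing about the functions $c_\alpha$, except that there are few of them. Put $\lambda:=p^{1/2}\rho^{1/4}$ and $T:=p^n\exp(-2\lambda^2n)$. Identify $\F_p^B$ with the space of functions on $G$ which vanish outside $B$.

Let $U\leq\F_p^B$ consist of those $f$ for which
\begin{equation}\label{eq:orth}
\sum_{y\in B}f(y)c_\alpha(y)q(y)=0
\end{equation}
whenever $|\alpha|\leq\rho\Delta$ and $\deg q\leq(\frac12-\lambda)\Delta$. Let $V\leq\F_p^B$ consist of those $g$ with $\deg g\leq(\frac12+\lambda)\Delta$. By Lemma \ref{lem:count}, the codimensions of $U$ and $V$ in $\F_p^B$ are at most $\exp(p\rho^{1/2}n)T$ and $T$ respectively. Their sum is at most
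$$
2\exp(p\rho^{1/2}n)T=2p^n\exp(-p\rho^{1/2}n)<|B|.
$$
Hence $\dim U+\dim V>|B|$.

The bilinear form $(f,g)\mapsto\sum_{y\in B}f(y)g(y)P_y(0)$ is non-degenerate on $\F_p^B$, because every $P_y(0)$ is non-zero. It therefore cannot vanish identically on $U\times V$. Choose $f\in U$ and $g\in V$ on which it is non-zero, and define
$$
P(h):=\sum_{y\in B}f(y)P_y(h)g(y+h).
$$
Then $P(0)\neq0$. If $P(h)\neq0$ then some summand is non-zero, so $h\in W$. Thus $P$ is a certificate for $W$.

It remains to bound the degree. Expand $g(y+h)=\sum_\beta h^\beta g_\beta(y)$, where $\deg g_\beta\leq\deg g-|\beta|$. Then
$$
P(h)=\sum_{\alpha,\beta}h^{\alpha+\beta}\sum_{y\in B}f(y)c_\alpha(y)g_\beta(y).
$$
When $|\beta|\geq2\lambda\Delta$ we have $\deg g_\beta\leq(\frac12-\lambda)\Delta$, and the inner sum vanishes by \eqref{eq:orth}. Consequently $\deg P\leq(\rho+2\lambda)\Delta\leq3p^{1/2}\rho^{1/4}\Delta$.
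\end{proof}

\section{Skew corners in every dimension}\label{sec:skew}

We now prove Theorem \ref{thm:skew}. View a non-empty set $S\subset G^k$ as a rooted tree whose nodes are the elements of $S_1,\dots,S_{k+1}$. Here $S_1=S$ is the set of leaves, and $S_{k+1}$ consists of the empty tuple, which is the root. The children of $\nu\in S_{j+1}$ are indexed by
$$
B_\nu:=\{y\in G:(y,\nu)\in S_j\}.
$$

\begin{lemma}[Pruning]\label{lem:prune}
Every $S\subset G^k$ of density $\delta>0$ has a non-empty subset for which each of the sets $B_\nu$ has density at least $\delta/k$ in $G$.
\end{lemma}

\begin{proof}
As long as some node $\nu\in S_{j+1}$ has $|B_\nu|<(\delta/k)p^n$, delete all leaves descending from $\nu$ and recompute the tree. Such a step removes fewer than $(\delta/k)p^{jn}$ leaves. For each $j\in\{1,\dots,k\}$ there are at most $p^{(k-j)n}$ possible nodes $\nu$, and none is treated twice. Hence fewer than $\delta p^{kn}$ leaves are removed in total.
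\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:skew}]
A skew corner in a subset of $S$ is also one in $S$. By Lemma \ref{lem:prune} we may therefore assume that $S$ is non-empty and that $|B_\nu|>2p^n\exp(-cn)$ for every node $\nu$ other than a leaf. Put
$$
\rho_j:=5p\,(10p)^{-4^{k-j}}\qquad(0\leq j\leq k).
$$
These numbers increase to $\rho_k=1/2$. They satisfy $\rho_0^{1/2}\geq c$ and
$$
3p^{1/2}\rho_{j-1}^{1/4}\leq\rho_j\qquad(1\leq j\leq k),
$$
the latter because $3p^{1/2}\leq(5p)^{3/4}$.

For $0\leq j\leq k$ and $\nu\in S_{j+1}$, let $W_\nu$ be the set of $h\in G$ for which there exists $x\in S$ with $(x_{j+1},\dots,x_k)=\nu$ and
$$
(x_i+h,\,x_{i+1},\dots,x_k)\in S_i\qquad(1\leq i\leq j).
$$
We claim that $W_\nu$ has a certificate of degree at most $\rho_j\Delta$.

If $j=0$ then $W_\nu=G$, and the constant function $1$ will do. Suppose that $j\geq1$ and that the claim holds for $j-1$. By definition, $h\in W_\nu$ if and only if there exists $y\in B_\nu$ with $y+h\in B_\nu$ and $h\in W_{(y,\nu)}$. The claim therefore follows from Lemma \ref{lem:step}, applied with $B=B_\nu$ and $\rho=\rho_{j-1}$.

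At the root we obtain a function $P$ with $\deg P\leq\Delta/2$ and $P(0)\neq0$, such that every $h$ in its support is the difference of a skew corner. Let $Q_1,\dots,Q_s$ be the polynomials in the statement, where $s=0$ is allowed. The function
$$
P\cdot\prod_{i=1}^s\bigl(1-Q_i^{p-1}\bigr)
$$
has degree less than $\Delta$ and is non-zero at the origin. By \eqref{eq:sum} it is also non-zero at some $h\neq0$, and this $h$ has the required properties.
\end{proof}

\section{Many skew corners and the proof of the domination theorem}\label{sec:count}

To pass from existence to counting we use Varnavides-type averaging, followed by the tensor power trick. For $S\subset G^k$, let $\tau(S)$ be the proportion of pairs $(x,h)\in G^k\times G$ which are skew corners in $S$. Pairs with $h=0$ are included.

\begin{lemma}[Polynomial supersaturation]\label{lem:super}
If $S\subset G^k$ has density $\delta$, then $\tau(S)\geq\delta^{(10p)^{4^k}}$.
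\end{lemma}

\begin{proof}
We may assume that $\delta>0$. With $c$ as in Theorem \ref{thm:skew}, let $m$ be the least positive integer for which $2k\exp(-cm)<\delta/2$. Then $\exp(cm)\ll_k1/\delta$. Choose $a\in G^k$ and a linear map $L:\F_p^m\to G$ independently and uniformly at random. Apply $L$ to tuples coordinatewise, and set
$$
S':=\{u\in(\F_p^m)^k:a+Lu\in S\}.
$$
The density of $S'$ has mean $\delta$, so it is at least $\delta/2$ with probability at least $\delta/2$. In that event Theorem \ref{thm:skew} provides a skew corner $(u,v)$ in $S'$ with $v\neq0$, and then $(a+Lu,Lv)$ is a skew corner in $S$.

For each fixed $u$ and each fixed $v\neq0$, the pair $(a+Lu,Lv)$ is uniform on $G^k\times G$. The union bound gives $\delta/2\leq p^{(k+1)m}\tau(S)$. Hence
\begin{equation}\label{eq:weak}
\tau(S)\gg_{p,k}\delta^{K},\qquad\text{where }K:=1+c^{-1}(k+1)\log p.
\end{equation}

Regard the Cartesian power $S^N$ as a subset of $(G^N)^k$. Its projections are the powers of the projections of $S$, so $\tau(S^N)=\tau(S)^N$. Applying \eqref{eq:weak} to $S^N$, taking $N$th roots and letting $N\to\infty$, we find that $\tau(S)\geq\delta^K$. Finally $1+(k+1)\log p\leq c^{-1}$, so $K\leq c^{-2}=(10p)^{4^k}$.
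\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:double}]
We may assume that $k\leq d$. Write a $d$-tuple as $(x,z)$, with $x\in G^k$ and $z\in G^{d-k}$. For each $z$ define
$$
S(z):=\{x\in G^k:\phi(x,z)\in A_\phi\text{ for all }\phi\in\Phi\},
$$
and let $\delta(z)$ be its density.

Suppose that $(x,h)$ is a skew corner in $S(z)$, and let $\phi\in\Phi$ have its first non-zero coefficient in position $j\leq k$. There exists $x'\in S(z)$ with $x'_j=x_j+h$ and $x'_i=x_i$ for $i>j$. Since $\phi$ does not involve the variables before position $j$, and its $j$th coefficient is $1$, we have
$$
\phi(x,z)+h=\phi(x',z)\in A_\phi.
$$
The left-hand side of the desired inequality is therefore at least $\E_z\tau(S(z))$. By Lemma \ref{lem:super} and convexity, this is at least $(\E_z\delta(z))^{(10p)^{4^k}}$.
\end{proof}

If $\Phi$ is monic of depth $k$, then so is $\Phi[m]$, provided that the new variables are placed last. Since $\Phi[m+1]=(\Phi[m])[1]$, induction gives the following.

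\begin{corollary}[Counting blow-ups]\label{cor:iterate}
If $\Phi$ is a monic system of depth $k\geq1$ over $\F_p$, then every $A\subset\F_p^n$ satisfies
$$t_{\Phi[m]}(A)\geq t_\Phi(A)^{E^m},\qquad\text{where }E:=(10p)^{4^k}.$$
\end{corollary}

Now let $p=2$, and let $\Phi$ be non-empty of critical number at most $k\leq d$. After an invertible change of variables, $\Phi$ is disjoint from the subspace on which the first $k$ coordinates vanish. The only non-zero scalar is $1$, so $\Phi$ is then monic of depth $k$. A change of variables alters neither $t_\Phi$ nor $t_{\Phi[m]}$, and so
\begin{equation}\label{eq:binary}
t_{\Phi[m]}(A)\geq t_\Phi(A)^{C_k^m}.
\end{equation}
This also holds trivially when $\Phi$ is empty.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the linear map $\vartheta:\F_2^e\to\F_2^d$ sends $\Psi$ into $\Phi$. Then $\iota(v):=(\vartheta v,v)$ is an injective linear map sending $\Psi$ into $\Phi[e]=\Phi\times\F_2^e$. If $L$ is a uniformly random linear map on $\F_2^{d+e}$, then $L\circ\iota$ is a uniformly random linear map on $\F_2^e$. Hence $t_\Psi(A)\geq t_{\Phi[e]}(A)$, and \eqref{eq:main} follows from \eqref{eq:binary}.

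If there is no such $\vartheta$, take $n=d$ and $A=\Phi$. Then $t_\Psi(A)=0$, while the identity map shows that $t_\Phi(A)>0$.
\end{proof}

\section{Bounding extremal densities and Ramsey numbers via domination}\label{sec:apps}

In this section we derive the corollaries stated in the introduction. Observe that a system over $\F_2$ of critical number $k$ maps to $\Pi_k$, by taking the quotient by a subspace which avoids it. Moreover $\Pi_k$ itself has critical number $k$.

\begin{proof}[Proof of Corollary \ref{cor:blowup}]
By \eqref{eq:binary} we have $t_{\Phi[m]}(A)\geq\delta^{C_k^m}\geq2^{d+m-n}$. This exceeds the contribution of the non-injective maps.
\end{proof}

\begin{lemma}[Supersaturation above the Bose--Burton threshold]\label{lem:greedy}
If $A\subset\F_2^n$ has density $1-2^{1-k}+\eps$ with $\eps>0$, then $t_{\Pi_k}(A)\geq\eps/4$.
\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_k$ in turn, requiring that $x_j+v\in A$ for every $v$ in the span of $x_1,\dots,x_{j-1}$. By the union bound, the proportion of admissible $x_j$ is at least $1-2^{j-k}+2^{j-1}\eps$. The product of these quantities is at least $\eps\prod_{i\geq1}(1-2^{-i})\geq\eps/4$.
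\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:es}]
Write the density of $A$ as $1-2^{1-k}+\eps$, and assume that $\eps>0$. As $A$ contains no copy of $\Psi$, Theorem \ref{thm:main} and Lemma \ref{lem:greedy} give
$$
(\eps/4)^{C_k^e}\leq t_\Psi(A)<2^{e-n}.
$$
Since $e\leq C_k^e$, it follows that $\eps<8\cdot2^{-n/C_k^e}$.
\end{proof}

\begin{lemma}[Ramsey multiplicity]\label{lem:mult}
Let $\Phi$ be a system in $d$ variables over $\F_p$. Suppose that every $r$-colouring of $\F_p^{n_0}\setminus\{0\}$ has a monochromatic copy of $\Phi$. Then for $n>n_0$, every $r$-colouring of $\F_p^n\setminus\{0\}$ has a colour class $A$ with $t_\Phi(A)\geq p^{-dn_0}/(2r)$.
\end{lemma}

\begin{proof}
A random linear map $L:\F_p^{n_0}\to\F_p^n$ is injective with probability at least $1/2$. In that case $L\iota(\Phi)$ is monochromatic for some injective linear map $\iota:\F_p^d\to\F_p^{n_0}$. There are at most $p^{dn_0}$ choices of $\iota$, and for each of them $L\iota$ is uniform. The result follows from the union bound.
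\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ramsey}]
(i) By the Graham--Rothschild theorem \cite{GR}, there exists $n_0=n_0(k,r)$ such that every $r$-colouring of $\F_2^{n_0}\setminus\{0\}$ has a monochromatic copy of $\Pi_k$. For $n>n_0$, Lemma \ref{lem:mult} and Theorem \ref{thm:main} provide a colour class $A$ with
$$
t_\Psi(A)\geq\bigl(2^{-kn_0}/(2r)\bigr)^{C_k^e}.
$$
This is at least $2^{e-n}$ once $n\geq C_k^e(kn_0+\log_2(2r))+e$, and then $A$ contains a copy of $\Psi$.

(ii) Suppose that there is no blue copy of $\Pi_t$. Let $R$ be the red class, and put $\delta_j:=t_{\Pi_j}(R)$, so that $\delta_0=1$. Write $D:=C_s^t$.

Fix $j<s$, and let $L$ be a random linear map on $\F_2^j\times\F_2^t$. By \eqref{eq:binary}, with probability at least $\delta_j^D-2^{t-n}$ it sends $\Pi_j[t]$ into $R$ and is injective on $\{0\}\times\F_2^t$. In that event $L(0,u)$ is red for some $u\neq0$, and so $L$ sends every non-zero element of $\F_2^j\times\{0,u\}$ into $R$. A union bound over $u$ gives
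$$
2^t\delta_{j+1}\geq\delta_j^D-2^{t-n}.
$$

Put $a_j:=(3D)^j$, and suppose inductively that $\delta_j\geq2^{-a_j}$. We have $a_jD+t+1\leq a_{j+1}\leq n$. Hence $2^{t-n}\leq2^{-a_jD-1}$, and
$$\delta_{j+1}\geq2^{-a_jD-t-1}\geq2^{-a_{j+1}}.$$
Thus $\delta_s>0$. As $0\notin R$, any linear map sending $\Pi_s$ into $R$ is injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:removal}]
Suppose that $\Phi$ has polynomial removal with exponent $C$. By Theorem \ref{thm:main} there exists $C'$ such that $t_\Psi\geq t_\Phi^{C'}$. If $t_\Psi(A)\leq\eps^{CC'}$, we may therefore delete at most $\eps2^n$ elements to obtain a set $A'$ with $t_\Phi(A')=0$. Since $\Phi\to\Psi$, we also have $t_\Psi(A')=0$. The converse is symmetric.

Fox and Lov\'asz \cite{FL} proved that there is an absolute constant $C$ with the following property. If $X,Y,Z\subset\F_2^n$ admit fewer than $\eta^C4^n$ solutions of $x+y+z=0$, then all solutions can be destroyed by deleting at most $\eta2^n$ elements from each set. Taking $X=Y=Z=A$ and $\eta=\eps/3$ shows that $\Pi_2$ has polynomial removal. A system of critical number two maps to $\Pi_2$, and $\Pi_2$ maps to any system containing three forms which sum to zero.
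\end{proof}

We finish with an application in odd characteristic.

\begin{corollary}[Blow-ups of Brauer quadruples]
There is an absolute constant $C$ such that the following holds for $r\geq2$ and $m\geq0$. If $n\geq C^{m+1}r^C$, then for every $r$-colouring of $\F_3^n\setminus\{0\}$ there are linearly independent $x,y,h_1,\dots,h_m$ for which
$$
\{x,\,x+y,\,x+2y,\,y\}+\{0,h_1\}+\dots+\{0,h_m\}
$$
is monochromatic.
\end{corollary}

\begin{proof}
Let $\Phi$ be the Brauer system. Prendiville \cite{Prendiville} proved that for some $n_0\ll r^{O(1)}$, every $r$-colouring of $\F_3^{n_0}\setminus\{0\}$ has a monochromatic Brauer quadruple. Its four points are non-zero, so $x$ and $y$ are linearly independent and the quadruple is a copy of $\Phi$. By Lemma \ref{lem:mult} and Corollary \ref{cor:iterate}, some colour class $A$ satisfies
$$
t_{\Phi[m]}(A)\geq\bigl(3^{-2n_0}/(2r)\bigr)^{30^{16m}}.
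$$
For $C$ sufficiently large this is at least $3^{m+2-n}$, so $A$ contains a copy of $\Phi[m]$.
\end{proof}

\appendix
\section{Limitations in odd characteristic}\label{sec:odd}

We first show that the exponent in Theorem \ref{thm:double} must grow with $p$, even for the system $\{x,y,x+y\}$. In particular, the theorem cannot be proved by a sequence of applications of Cauchy--Schwarz which is the same in every characteristic. The construction is a variant of Behrend's \cite{Behrend}.

\begin{proposition}[Dependence on the characteristic]
Let $p\geq5$. If the inequality in Theorem \ref{thm:double} holds for $\Phi=\{x,y,x+y\}$ and all $n$ with exponent $E$, then $E\geq\log p/\log64$.
\end{proposition}

\begin{proof}
Put $K:=\lfloor p/4\rfloor\geq p/8$. Among pairs $x,y\in\{0,\dots,K-1\}^n$, let $(a_1,a_2,a_3)$ be the most popular value of $(|x|^2,|y|^2,|x+y|^2)$, where $|\cdot|$ is the Euclidean norm. Let $A_1$ and $A_2$ be the subsets of $\{0,\dots,K-1\}^n$ on which the squared norm is $a_1$ and $a_2$ respectively. Let $A_3$ be the subset of $\{0,\dots,2K-1\}^n$ on which it is $a_3$. Reduce these sets modulo $p$. The density of pairs with $x\in A_1$, $y\in A_2$ and $x+y\in A_3$ is at least $64^{-n}(4nK^2)^{-3}$.

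Suppose that such a pair also satisfies $x+h\in A_1$, $y+h\in A_2$ and $x+y+h\in A_3$. Each of these conditions determines an integer lift of $h$. The three lifts agree, since they are congruent modulo $p$ and their coordinates differ by less than $3K<p$. For this common lift,
$$
2x\cdot h=2y\cdot h=2(x+y)\cdot h=-|h|^2,
$$
which forces $h=0$. The doubled density is therefore at most $p^{-n}$. The result follows on letting $n\to\infty$.
\end{proof}

Our method stops short of Conjecture \ref{conj} for the following reason. The fibres of a homomorphism over $\F_3$ may contain whole lines, so one would need a version of Lemma \ref{lem:step} with $y,y+h,y+2h\in B$. The natural candidate for a certificate is
$$\sum_yf(y)P_y(h)g(y+h)g'(y+2h).$$
Even when every $P_y$ equals $1$, our degree count bounds its degree only by about $\Delta/2$. That is enough for the cap set theorem. However, it leaves too many coefficients for the conditions \eqref{eq:orth} to be imposed at the next stage. We do not know how to prove the conjecture when $\Phi$ is the Brauer system and $\Psi=\Phi\times\F_3$.

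\end{document}
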